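# Moore's conjecture holds at large primes, and Anick's conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a simply connected finite complex of dimension $n$. If $X$ is rationally hyperbolic, we prove that $\pi_*(X)$ has $p$-torsion of unbounded order for every prime $p\ge (n+3)/2$. With a theorem of McGibbon and Wilkerson, this proves Moore's conjecture for every $X$ at all but finitely many primes. For $p>2n$ the number of torsion summands grows exponentially. We also construct a 16-dimensional complex for which Anick's conjectured loop space decomposition fails at every odd prime. What survives of Anick's conjecture is that, for every $X$ and every $p>2n$, the space $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore spaces.

## 1. Introduction

A simply connected finite complex $X$ is *elliptic* if $\pi_*(X)\otimes\mathbb Q$ is finite dimensional, and *hyperbolic* otherwise. It has an *exponent at $p$* if a single power of $p$ kills all $p$-torsion in $\pi_*(X)$. Much of the work on loop space decompositions is directed at three conjectures.

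* **Moore** (see [Se]). For each prime $p$, $X$ has an exponent at $p$ if and only if it is elliptic.
* **Anick** [An4]. For all but finitely many $p$, the space $\Omega X_{(p)}$ is a finite type product of spheres, loop spaces of spheres, and the spaces $S^{2m+1}\{p^s\}$ and $T^{2m+1}\{p^s\}$ of Cohen, Moore and Neisendorfer [CMN].
* **Huang–Theriault** [HT, Conjecture 1.6], following Huang–Wu [HW]. If $X$ is hyperbolic, the number of $\mathbb Z/p^s$-summands in $\pi_*(X)$ grows exponentially, for all $p$ and $s$.

### Previous results

McGibbon and Wilkerson [MW] proved that an elliptic complex satisfies Anick's conjecture and has an exponent at all but finitely many primes.

The hyperbolic half of Moore's conjecture has been known only under extra hypotheses, even at large primes. Selick [Se] proved it at odd primes for suspensions with torsion-free homology. Anick [An2] proved it at large primes for two-cones. Stelzer [St] proved it at large primes $p$ for which $H_*(\Omega X)$ has no $p$-torsion, and at odd primes for a class of formal spaces. The torsion hypothesis can fail at every prime [An1, Av].

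There are further results on the three conjectures for particular families. These include suspensions [HW, Bo], polyhedral products [HST, SV, El], connected sums [Th], and Huang's complexes with a spherical pair [Hu], which were the starting point of this paper.

### New results

**Theorem A.** *Let $X$ be an $r$-connected finite complex of dimension $n>r\ge1$. Let $p$ be a prime such that*
$$\text{(i)}\quad n\le 2p-3\qquad\text{or}\qquad\text{(ii)}\quad \frac{n-1}{r}<p-\frac32 .$$
*If $X$ is hyperbolic, then $X$ has no exponent at $p$.*

Combining this with [MW] gives the following.

**Corollary.** *Every simply connected finite complex satisfies Moore's conjecture at all but finitely many primes. In particular, one that has an exponent at every prime is elliptic.*

**Theorem B.** *Let $X$ be hyperbolic of dimension $n$, let $p>2n$, and let $s\ge1$. The number of cyclic $p$-primary summands of order at least $p^s$ in $\bigoplus_{i\le M}\pi_i(X)$ grows at least exponentially with $M$. In particular, $X$ is $p$-hyperbolic in the sense of* [HW, Bo].

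**Theorem C.** *Let $X$ be a simply connected finite complex of dimension $n\ge 2$.*

1. *If $n\le2p-3$, then $\Sigma^\infty\Omega X$ is $p$-locally a wedge of spheres and Moore spectra.*
2. *If $p>2n$, then $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore spaces.*

Thus all reduced powers $\mathcal P^i$, $i>0$, vanish on $H^*(\Omega X;\mathbb F_p)$ when $n\le 2p-3$. Anick [An3] proved that $p$-th powers vanish at large primes. Part (1) fails for $S^3\cup_{\alpha_1}e^{2p+1}$, so its range is nearly optimal. The next theorem shows that the number of suspensions in (2) is optimal.

**Theorem D.** *There is a simply connected finite complex $X$ of dimension $16$ such that, for every odd prime $p$, the space $\Sigma\Omega X_{(p)}$ is not a retract of a wedge of spheres and Moore spaces. Anick's decomposition fails for $X$ at every odd prime.*

Theorem A rests on a universal estimate which needs no finiteness hypothesis.

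**Theorem E.** *Let $X$ be a simply connected space, $p$ a prime, and $N\ge1$. There is a homomorphism $\rho:H_N(\Omega X;\mathbb Z_{(p)})\to\pi_N(\Omega X)_{(p)}$ whose composite with the Hurewicz map $h$ is*
$$\rho h=p^{\lfloor N/(2p-3)\rfloor+2}.$$

Mathew [Ma] proved linear bounds of this kind for spectra and infinite loop spaces. The example $\Omega X=BU$ shows that the slope cannot be less than $1/(2p-2)$.

I do not settle Moore's conjecture at small primes, and I do not make the excluded primes in [MW] explicit. Theorem B gives summands of order at least $p^s$, rather than exactly $p^s$.

The proof of Theorem A does not try to split a sphere off $\Omega X$. It produces maps $S^N\to\Omega X\to\Omega^\infty\Sigma^\infty S^N$ of degree $p^a$, with $a$ well below $N/2$. The sphere $S^N$ carries classes of stable order about $p^{N/2}$, and these survive the composite. Detecting torsion by the image of $J$ follows Selick [Se].

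## 2. Conventions and quoted results

Put $R=\mathbb Z_{(p)}$ and $q=2p-3$. For a real number $a$, an object is *$a$-connective* if its homotopy groups vanish in degrees less than $a$. Fibres are homotopy fibres.

For a based simplicial set $Y$, let $R[Y]$ be the reduced free simplicial $R$-module. Then $\pi_*R[Y]=\widetilde H_*(Y;R)$, and $Y\to R[Y]$ induces the Hurewicz map. Let $FY\simeq\Omega\Sigma Y$ be Milnor's free simplicial group. Write $L(V)=\bigoplus_{w\ge 1}L_w(V)$ for the free Lie algebra on a free module $V$.

We use the following classical facts.

**(Q1)** For a free group $F$ with lower central series $\Gamma_w$, there is a natural isomorphism $\Gamma_w/\Gamma_{w+1}\cong L_w(F_{ab})$. This group is a direct summand of $F_{ab}^{\otimes w}$ (Magnus, Witt). If $G$ is the Kan loop group of a simply connected space, or $G=FY$ with $Y$ connected, then the connectivity of $\Gamma_wG$ tends to infinity with $w$ (Curtis [Cu]).

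**(Q2)** For $w\ge2$, the weight $w$ part of the Chevalley–Eilenberg complex of $L=L(V)$ is exact:
$$0\to(\Lambda^wL)_w\to\cdots\to(\Lambda^2L)_w\to L_w\to0 .$$
If $V$ is an $a$-connective simplicial free $R$-module with $a\ge1$, then $\Lambda^jV$ is $(a+j-1)$-connective, by décalage [Il, I.4.3.2].

**(Q3)** If $W$ is an $a$-connective $p$-local spectrum, then $W\to HR\wedge W$ has $(a+q)$-connective fibre. If $W$ is an $a$-connective $p$-local space, with $a\ge2$ an integer, then $W\to R[W]$ has $\min(2a-1,a+q)$-connective fibre (Serre, Freudenthal).

**(Q4)** Let $p$ be odd, $j\ge1$, and $t=2(p-1)p^{j-1}-1$. The finite group $\pi_{2j+1+t}(S^{2j+1})_{(p)}$ contains an element whose stabilization has order $p^j$ (Gray [Gr]).

**(Q5)** If $X$ is hyperbolic, there is $\gamma>1$ such that $\sum_{i\le M}\operatorname{rank}\pi_i(X)\ge\gamma^M$ for all large $M$ [FHT, §33].

## 3. The Hurewicz map of a loop space

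Define
$$g(w)=\min_{s\in\mathbb Z_{\ge0}}\left(w/p^s+sq\right).$$
This function is increasing and concave, with $g(0)=0$, so it is subadditive. Also $g(1)=1$, $g(p)=p$, and $g(p^aw)\le g(w)+aq$.

**Lemma 3.1.** *If $V$ is a $c$-connective simplicial free $R$-module, with $c\ge1$, then $L_w(V)$ is $(c-1+g(w))$-connective.*

*Proof.* We use induction on $w$, the case $w=1$ being trivial. By (Q2) it suffices to show that $(\Lambda^jL)_w$, shifted up by $j-2$, has the stated connectivity for each $j\ge2$.

Write an integer $m$ as a sum of powers $p^{a_t}$, each occurring fewer than $p$ times. The corresponding multinomial coefficient is prime to $p$. So $\Lambda^m$ is a natural retract of $\bigotimes_t\Lambda^{p^{a_t}}$. Hence $(\Lambda^jL)_w$ is a sum of retracts of products
$$\bigotimes_t\Lambda^{p^{a_t}}(L_{i_t}),\qquad \sum_t p^{a_t}=j,\quad\sum_t p^{a_t}i_t=w .$$
All $i_t$ are less than $w$. By induction and (Q2), such a product, shifted by $j-2$, has connectivity at least
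$$\sum_t\bigl(c-1+g(i_t)+2p^{a_t}-1\bigr)-2 .$$

A term with $a_t=0$ equals $c-1+g(i_t)+1$. A term with $a_t\ge1$ is at least $c-1+g(p^{a_t}i_t)+2$, because $2p^a-3\ge aq$ for $a\ge1$. Since $j\ge2$, there are either at least two terms or a term of the second kind. Subadditivity of $g$ finishes the proof. ∎

For a free group $F$, let $\mathcal N_wF=(F/\Gamma_wF)_{(p)}$ be the localized nilpotent quotient. Apply this degreewise to a $c$-connective simplicial group $G$ as in (Q1). Localization of nilpotent groups is exact, so (Q1) and Lemma 3.1 show that
$$G_{(p)}\to\mathcal N_wG\quad\text{has $(c-1+g(w))$-connective fibre.}\tag{3.1}$$

The next lemma is an integral form of the Malcev–Lazard correspondence.

**Lemma 3.2.** *Let $w\ge2$. Suppose that $p^e\ge w$, or that $w\le p$ and $e=0$. There is a based map of sets*
$$E:R[F]\to\mathcal N_wF,$$
*natural for all homomorphisms of free groups, with $E(f)=f^{p^e}$ for $f\in F$. The image of $E(\sum n_ff)$ in $F_{ab}\otimes R$ is $p^e\sum n_f[f]$.*

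*Proof.* Let $I$ be the augmentation ideal of the group ring $RF$, and put $J=I/I^w$. By the Magnus expansion, $R\oplus J$ is a truncated tensor algebra, and $F/\Gamma_w$ embeds in the $p$-local nilpotent group $1+J$. Thus $\mathcal N_wF\subset1+J$.

The rationalization $K$ of $F/\Gamma_w$ is a subgroup of $1+J\otimes\mathbb Q$, and $\log K$ is a rational Lie subalgebra of $J\otimes\mathbb Q$ (see [Qu, Appendix A]). We claim that
$$K\cap(1+J)=\mathcal N_wF .$$
Suppose an element of the intersection lies in the $i$-th lower central subgroup of $K$, with $i<w$. Its leading term is both a rational Lie element and an $R$-integral tensor. By (Q1) it lies in $L_i(F_{ab}\otimes R)$. Multiplying by an element of $\mathcal N_wF$ removes this term, and the claim follows by induction.

Now define
$$E\Bigl(\sum n_ff\Bigr)=\exp\Bigl(p^e\sum n_f\log f\Bigr)\in K .$$
The logarithm has denominators $k<w$. If $p^e\ge w$, then $p^e\log f\in pJ$. Since $p^k/k!\in R$, the exponential lies in $1+J$. If $w\le p$, all denominators in both series are units. In either case $E$ takes values in $\mathcal N_wF$. The remaining properties are visible in the formula. ∎

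Put $e(d)=\lfloor d/q\rfloor+2$. We have
$$g(p^{e(d)})>d.\tag{3.2}$$
Indeed, let $s_0=\lfloor d/q\rfloor$. For $s>s_0$ we have $sq>d$. For $s=s_0-t$ with $t\ge0$, we have $p^{t+2}\ge(t+1)q$, so $p^{t+2}+sq\ge(s_0+1)q>d$.

**Proof of Theorem E.** Let $G$ be the Kan loop group of $X$. Take $e=e(N)$ and $w=p^e$. By (3.1) and (3.2), $\pi_N\mathcal N_wG=\pi_N(G)_{(p)}$. Lemma 3.2 gives a based simplicial map $E:R[G]\to\mathcal N_wG$. Let $\rho=\pi_N(E)$. The composite $G\to R[G]\to\mathcal N_wG$ is the $p^e$-th power map, which induces multiplication by $p^e$ on $\pi_N$. ∎

The same argument gives a stable estimate. A slightly sharper one is in [Ma].

**Lemma 3.3.** *Let $Z$ be a finite $p$-local spectrum of dimension at most $N+d$, with $d\ge0$. For every $\xi\in H^N(Z;R)$, the class $p^{e(d+1)}\xi$ is induced by a map $Z\to S^N_{(p)}$.*

*Proof.* A high suspension of the Spanier–Whitehead dual of $Z$ is the localized suspension spectrum of a $c$-connective complex $Y$, with $c\ge1$, in such a way that $\xi$ corresponds to a class in $\widetilde H_{c+d}(Y;R)$.

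Take $e=e(d+1)$ and $w=p^e$. The composite
$$R[Y]\subset R[FY]\xrightarrow{E}\mathcal N_wFY\to R[Y]$$
is multiplication by $p^e$. By (3.1) and (3.2), $\pi_{c+d}\mathcal N_wFY=\pi_{c+d+1}(\Sigma Y)_{(p)}$. Hence $p^e$ times the class is stably spherical. Now dualize. ∎

## 4. Splitting the loop space

In Sections 4–6, $X$ is a simply connected finite complex of dimension $n\ge 2$ and $G$ is its Kan loop group. Put $H_N=H_N(G;R)$, a finitely generated $R$-module.

We work in three homotopy theories:

* based $G$-spaces, with underlying equivalences;
* modules over $A=(\Sigma^\infty G_+)_{(p)}$;
* modules over the chain algebra $C=R[G_+]$.

These are the local systems on $X$ of based spaces, of $p$-local spectra, and of chain complexes. Write $R[W]$ for the $C$-module of chains on an object $W$ of either of the first two kinds.

A *cell* is a free cell, modelled on $G_+\wedge S^d_{(p)}$, $\Sigma^dA$ or $\Sigma^dC$. The *$G$-dimension* is the largest dimension of such a cell. Obstruction theory gives:

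> **(Lift)** A map from a cell object of $G$-dimension at most $d$ lifts along any equivariant map whose fibre is $p$-local and $d$-connective.

The key observation is that the truncations $C_N=\tau_{\ge N}C$ have cells in a range whose width does not depend on $N$. Here $C_N$ has homology $H_i$ in degrees $i\ge N$, and zero homology below $N$.

**Lemma 4.1.** *The $C$-module $C_N$ is equivalent to a finite cell module with cells in dimensions $N,\dots,N+n-1$.*

*Proof.* This is clear for $N=0$, so let $N\ge1$. Build a minimal cell approximation of $C_N$: at each stage, attach cells for a minimal generating set of the lowest homology group of the cofibre. The ring $H_0C=R$ is local. So, as usual for minimal resolutions, the number of $i$-cells is $\dim H_i((C_N)_{hG};\mathbb F_p)$. This is zero for $i<N$.

The mod $p$ homology of $\tau_{<N}C$ vanishes above degree $N$. As $BG\simeq X$ has dimension $n$, the mod $p$ homology of $(\tau_{<N}C)_{hG}$ vanishes above $N+n$. Finally $C_{hG}\simeq R$. The cofibre sequence
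$$(C_N)_{hG}\to R\to(\tau_{<N}C)_{hG}$$
now shows that there are no cells above dimension $N+n-1$. ∎

**Proof of Theorem C(1).** Let $W'$ be an $N$-connective $A$-module, and let $W$ be a cell $A$-module of $G$-dimension at most $N+q$. Then every $C$-map $R[W]\to R[W']$ is induced by an $A$-map $W\to W'$. Indeed, its adjoint $W\to R[W']$ lifts to $W'$ by (Q3) and (Lift).

Assume $n\le q$. Apply this observation successively to the attaching maps in Lemma 4.1. We obtain $A$-modules $W_N$, with cells in dimensions $N,\dots,N+n-1$, such that $R[W_N]\simeq C_N$. We take $W_0=A$. The $G$-dimension of $W_{N+1}$ is at most $N+q$, so the truncation maps $C_{N+1}\to C_N$ are realized as well. This gives a tower
$$\cdots\to W_2\to W_1\to W_0=A .$$
The composite $W_N\to A$ is an isomorphism on homology in degrees at least $N$.

Now forget the action. The spectrum $W_N$ is $N$-connective with $\pi_NW_N=H_N$. So it receives a map from the Moore spectrum $M(H_N,N)$ that is an isomorphism on $N$-th homology. The resulting map $\bigvee_NM(H_N,N)\to A$ is a homology isomorphism, hence an equivalence. Removing the summand with $N=0$ gives the splitting of $\Sigma^\infty G_{(p)}$. ∎

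All but the first few stages of this tower exist unstably.

**Lemma 4.2.** *Suppose $n\le q$. There are a simply connected $p$-local based $G$-complex $V$ of $G$-dimension at most $2n$, and a based $G$-map $V\to R[G_+]$, with the following property. For each $N>n$ there is a non-equivariant map from the Moore space $M(H_N,N)$ to $V$ such that $M(H_N,N)\to V\to R[G_+]$ is an isomorphism on $\pi_N$.*

*Proof.* For $N\ge n+1$ we have $N+n\le\min(2N-1,N+q)$. Repeat the preceding construction with the unstable half of (Q3). It gives a tower of $N$-connective $G$-spaces $V_N$, for $N\ge n+1$, realizing the tower of the $C_N$.

Take $V=V_{n+1}$, with the map adjoint to $R[V]\simeq C_{n+1}\to C$. The Moore space maps to $V_N$ because $\pi_NV_N=H_N$, and hence it maps to $V$. ∎

**Proof of Theorem C(2).** The hypothesis $p>2n$ implies $n\le q$. Let $Y=\Sigma(G_+)$, a connected based $G$-space. Lemma 3.2, with $w=p$ and $e=0$, gives a section
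$$R[Y]\to\mathcal N_pFY$$
of abelianization. It is equivariant by naturality. By (3.1), the fibre of $(FY)_{(p)}\to\mathcal N_pFY$ is $p$-connective.

The suspension $\Sigma V$ has $G$-dimension at most $2n+1\le p$. So the map $\Sigma V\to R[Y]$ from Lemma 4.2 lifts to $(FY)_{(p)}\simeq\Omega\Sigma Y_{(p)}$. Restricting to Moore spaces and taking adjoints gives, for $N>n$, maps
$$M(H_N,N+2)\to\Sigma^2(G_+)_{(p)}\to\Sigma^2G_{(p)}$$
that are isomorphisms on homology in degree $N+2$.

For $1\le N\le n$, choose a map $M(H_N,N+1)\to R[Y]$ that is an isomorphism on $\pi_{N+1}$. Its source has dimension at most $n+2\le p$, so it lifts in the same way, non-equivariantly. The wedge of all the resulting maps is a homology isomorphism of simply connected spaces. ∎

## 5. Proof of Theorem A

Let $b_N$ be the rank of $\pi_N(G)=\pi_{N+1}(X)$.

**Lemma 5.1.** *Let $p$ be odd. Suppose there are classes $x_1,\dots,x_b\in\pi_N(G)_{(p)}$ and stable maps $f_1,\dots,f_b:\Sigma^\infty G\to S^N_{(p)}$ such that $f_ix_k$ has degree $p^a\delta_{ik}$. Let $a<j\le(N-1)/2$ and $t=2(p-1)p^{j-1}-1$. Then $\pi_{N+t+1}(X)$ has at least $b$ cyclic $p$-primary summands of order at least $p^{j-a}$.*

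*Proof.* Suspend the element of (Q4) to $\alpha\in\pi_{N+t}(S^N)_{(p)}$. The classes $x_i\circ\alpha$ generate a finite subgroup of $\pi_{N+t}(G)_{(p)}$. Stabilization followed by $(f_1,\dots,f_b)$ maps this subgroup onto a copy of $(\mathbb Z/p^{j-a})^b$.

For a finite abelian $p$-group $T$, the number of cyclic summands of order at least $p^s$ is the minimal number of generators of $p^{s-1}T$. This number cannot increase on passing to a subgroup or a quotient. ∎

Under hypothesis (ii) we use the Eilenberg–Moore tower in place of Theorem C.

**Lemma 5.2.** *Let $X$ be $r$-connected and put $\nu=(n-1)/r\ge 1$. For each $N\ge 1$ there is an integer $e'\le((\nu-1)N+1)/q+2$ such that every class in $p^{e'}H^N(G;R)$ is induced by a stable map to $S^N_{(p)}$.*

*Proof.* Define $A$-modules $J_i$ by $J_0=A$ and
$$J_{i+1}=\operatorname{fib}(J_i\to O_i),\qquad O_i=(J_i)_{hG}\ \text{ with trivial action}.$$
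On homotopy orbits, $J_i\to O_i$ becomes a section of the projection $X_+\wedge O_i\to O_i$. Hence $O_{i+1}\simeq\Sigma^{-1}X\wedge O_i$, and so $O_i\simeq(\Sigma^{-1}\Sigma^\infty X)^{\wedge i}_{(p)}$. This is a finite, $ir$-connective spectrum of dimension at most $i(n-1)$.

Each $J_i$ is bounded below. Since $G$ is connected, its lowest homotopy group agrees with that of $O_i$. Thus $J_i$ is also $ir$-connective.

Take $k=\lfloor N/r\rfloor$. Then $H^N(J_{k+1};R)=0$, so every class in $H^N(A;R)$ comes from the cofibre $Z=A/J_{k+1}$. This spectrum is filtered with quotients $O_0,\dots,O_k$. It is therefore finite, of dimension at most $\nu N$. Apply Lemma 3.3. ∎

**Proof of Theorem A.** Either hypothesis forces $p\ge3$. Choose $x_1,\dots,x_{b_N}\in\pi_N(G)_{(p)}$ and homomorphisms $\varphi_i:\pi_N(G)_{(p)}\to R$ with $\varphi_i(x_k)=\delta_{ik}$. With $\rho$ as in Theorem E, represent $\varphi_i\rho$ by $\xi_i\in H^N(G;R)$. Then
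$$\langle\xi_i,h(x_k)\rangle=p^{e(N)}\delta_{ik}.$$

In case (i), Theorem C(1) shows that each $\xi_i$ is induced by a stable map to $S^N_{(p)}$. In this case put $\nu=1$. In case (ii), use Lemma 5.2 with $\nu=(n-1)/r$. In both cases Lemma 5.1 applies with
$$a\le\frac{\nu N+1}{q}+4,\qquad\text{and}\qquad\varepsilon:=\frac12-\frac{\nu}{q}>0 .$$

Take $j=\lfloor(N-1)/2\rfloor$, so that $j-a\ge\varepsilon N-6$. For every large $N$, some homotopy group of $X$ therefore has at least $b_N$ cyclic $p$-primary summands of order at least $p^{\varepsilon N-6}$. If $X$ is hyperbolic, then $b_N>0$ for infinitely many $N$. ∎

## 6. Exponential growth

The stem $t$ in Lemma 5.1 is exponential in $j$. To keep it linear in $N$, we must reduce the loss $a$ to about $\log_pN$.

Let $\mathsf P_N\subset H_N/\text{torsion}$ consist of the classes having a nonzero multiple in the Hurewicz image. By the Milnor–Moore theorem this is the lattice of primitives, a direct summand of rank $b_N$. Scott [Sc] studied this lattice and showed that its quotient by the Hurewicz image is torsion. We bound the exponent of that quotient.

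**Proposition 6.1.** *Let $p>2n$, $N>n$ and $e=\lceil\log_p(N+1)\rceil$. Then $p^e\mathsf P_N$ lies in the image of $\pi_N(G)_{(p)}$.*

We need an algebraic lemma. Let $\operatorname{Lie}(k)$ be the multilinear part of the free Lie algebra over $R$ on $k$ letters.

**Lemma 6.2.** *If $p$ is odd and $U$ is a free $R$-module, then $H_t(\Sigma_k;\operatorname{Lie}(k)\otimes U^{\otimes k})=0$ for $0<t<p-1$.*

*Proof.* Put $L^h_k=(\operatorname{Lie}(k)\otimes U^{\otimes k})_{h\Sigma_k}$ and $L^h=\bigoplus_kL^h_k$. We prove by induction on $k$ that $L^h_k\to L_k(U)$ has $(p-1)$-connective fibre. This is clear for $k=1$.

For $k\ge2$, the multilinear part of (Q2) is an exact sequence of $R\Sigma_k$-modules
$$0\to K_k\to\cdots\to K_2\to K_1=\operatorname{Lie}(k)\to0 .$$
Apply $(-\otimes U^{\otimes k})_{h\Sigma_k}$ and map, by substitution, to the exact sequence (Q2) for $U$. The group $\Sigma_j$ acts freely on the multilinear part of $L^{\otimes j}$. By Shapiro's lemma, the $j$-th comparison map is therefore the weight $k$ part of
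$$\bigl((L^h)^{\otimes j}\otimes\operatorname{sgn}\bigr)_{h\Sigma_j}\to\Lambda^jL(U).$$

Call its fibre $\phi_j$. For $j\ge2$ only weights less than $k$ occur in the factors. By induction, $\phi_j$ is $(p-1)$-connective for $2\le j<p$, because $j!$ is then a unit. For $j\ge p$ it is $1$-connective, because the sign coinvariants of a tensor power form the exterior power when $2$ is a unit.

By exactness, $\phi_1$ has a finite filtration with quotients $\Sigma^{j-2}\phi_j$ for $j\ge2$. Each of these is $(p-1)$-connective. ∎

We also use the Goodwillie tower $\{P_k\}$ of the identity functor on based spaces [Go, Jo, AM, Ch]. It is a natural tower of principal fibrations with $P_0=*$, and it converges on simply connected spaces. The fibre of $\Omega P_k\Sigma Y\to\Omega P_{k-1}\Sigma Y$ is
$$\Omega^\infty\bigl((\mathcal L_k\wedge Y^{\wedge k})_{h\Sigma_k}\bigr).$$
Here $\mathcal L_k$ is non-equivariantly a finite wedge of $0$-spheres, and $H_0(\mathcal L_k;R)\cong\operatorname{Lie}(k)$ as a $\Sigma_k$-module. In particular, for connected $Y$, the map $\Omega\Sigma Y\to\Omega P_N\Sigma Y$ is an isomorphism on $\pi_N$.

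**Proof of Proposition 6.1.** For a based set $S$, the space $P_N\Sigma S$ is connected and nilpotent. Put
$$\Phi(S)=\Omega\bigl((P_N\Sigma S)_{(p)}\bigr),\qquad\Pi(S)=\pi_0\Phi(S).$$
By Lemma 6.2 and (Q3), applied to each layer, $\pi_t\Phi(S)=0$ for $0<t<p-1$. For all $t>0$ these groups are torsion, since the spectra defining the layers have rational homology only in degree zero.

Extend $\Phi$ and $\Pi$ to based simplicial sets by applying them degreewise and realizing. The fibre of $\Phi(Y)\to\Pi(Y)$ is the realization of the identity components. It is therefore $p$-local and $(p-1)$-connective, with torsion homotopy groups.

The tower is principal, so $\Pi(S)$ is a $p$-local nilpotent group of class at most $N$. The natural map $FS=\pi_1\Sigma S\to\Pi(S)$ thus factors through $\mathcal N_{N+1}FS$. Since $p^e\ge N+1$, Lemma 3.2 gives a natural based map
$$\theta:R[Y]\to\Pi(Y),\qquad\theta(y)=y^{p^e}\quad(y\in Y).$$

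Take $V$ from Lemma 4.2. As $2n\le p-1$, the $G$-map $V\to R[G_+]\to\Pi(G_+)$ lifts to $\Phi(G_+)$. Forget the action and apply $G_+\to G$. Every $z\in H_N$ comes from $\pi_NV$. Hence $\theta_*z\in\pi_N\Pi(G)$ lifts to some $\tilde z\in\pi_N\Phi(G)$.

Let $\eta:G\to\Phi(G)$ be the unit. The assembly map and a retraction $\Omega\Sigma G\to G$ give a homomorphism
$$\sigma:\pi_N\Phi(G)\to\pi_N(\Omega P_N\Sigma G)_{(p)}\cong\pi_N(\Omega\Sigma G)_{(p)}\to\pi_N(G)_{(p)}$$
with $\sigma\eta_*=\mathrm{id}$.

Now suppose $p^mz=h(x)$. Then $p^m\tilde z$ and $p^e\eta_*x$ have the same image in $\pi_N\Pi(G)$, so they differ by a torsion element. Applying $h\sigma$ gives $p^mh(\sigma\tilde z)=p^{e+m}z$ modulo torsion. Hence $h(\sigma\tilde z)=p^ez$ modulo torsion. ∎

**Proof of Theorem B.** Let $N$ be large. Choose a basis $z_i$ of $\mathsf P_N$ and dual classes $\xi_i\in H^N(G;R)$. By Proposition 6.1, $p^ez_i$ is spherical modulo torsion. By Theorem C(1), $\xi_i$ is induced by a stable map to $S^N_{(p)}$. So Lemma 5.1 applies with $b=b_N$, $a=e$ and $j=e+s$.

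Since $p^e\le pN$, the stem satisfies $t<2p^{s+1}N$. Put $K=2p^{s+1}+1$. For every large $N$, some $\pi_i(X)$ with $i\le KN$ has at least $b_N$ cyclic $p$-primary summands of order at least $p^s$.

By (Q5), for large $M$ there is $N\le M/K$ with $b_N\ge\gamma^{\lfloor M/K\rfloor}/M$. These $N$ tend to infinity with $M$, because each $b_N$ is finite. ∎

## 7. The counterexample to Anick's conjecture

In this section $p$ is odd, $\mathbb F=\mathbb F_p$, and $\beta$ is the Bockstein.

Each space in Anick's list is a $p$-local retract of the loop space of a sphere or of a Moore space [CMN]. Apply the James splitting, the splitting of a suspended product, and the splitting of smash products of odd-primary Moore spaces. They show that Anick's decomposition makes $\Sigma\Omega X_{(p)}$ a retract of a wedge of spheres and Moore spaces; compare [SV, §2.2]. So the second assertion of Theorem D follows from the first.

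### 7.1. An obstruction

**Lemma 7.1.** *Suppose $v\in H_{2m}(\Omega X;\mathbb F)$ is primitive, $u=\beta v$ is nonzero, and $uv=vu$. Then $\Sigma\Omega X_{(p)}$ is not a retract of a wedge of spheres and Moore spaces.*

*Proof.* Suppose it is. Choose $a\in H^{2m-1}(\Omega X;\mathbb F)$ with $\langle a,u\rangle=1$, and put $b=\beta a$. Then $\langle b,v\rangle=\pm1$.

Let $P=S^{2m}\cup_pe^{2m+1}$. On a sphere or a Moore space, every mod $p$ cohomology class of degree $2m$ is induced by a map to $P$. The same then holds for $\Sigma\Omega X$. Thus $a$ is pulled back from the bottom class $a_0\in H^{2m-1}(\Omega P;\mathbb F)$.

The class $b_0=\beta a_0$ comes from $\Omega S^{2m+1}$, so $b_0^p=0$. Hence $\beta(a_0b_0^{p-1})=0$. The homology of $\Omega P$ is the tensor algebra on a $\beta$-acyclic complex, so it is $\beta$-acyclic in positive degrees. Therefore $a_0b_0^{p-1}$ is in the image of $\beta$, and so is $ab^{p-1}$.

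On the other hand, applying $\beta$ to $vu=uv$ gives $2u^2=0$. Hence $\beta(uv^{p-1})=0$. Since $u$ and $v$ are primitive,
$$\langle ab^{p-1},uv^{p-1}\rangle=\pm(p-1)!\ne0 .$$
A Bockstein coboundary cannot pair nontrivially with a Bockstein cycle. ∎

We must produce such a pair for all odd $p$ using only finitely many cells.

To show that classes are nonzero we use local systems of $\mathbb F$-chain complexes. Such a system on $Z$, with fibre $\mathcal M$, is a map $Z\to B\operatorname{Aut}(\mathcal M)$. Equivalently, it is a differential graded module over $C_*(\Omega Z;\mathbb F)$. It gives an action of $H_*(\Omega Z;\mathbb F)$ on $H_*\mathcal M$, and local systems glue over homotopy pushouts.

For $d\ge1$, the group $\pi_{d+1}B\operatorname{Aut}(\mathcal M)$ consists of the degree $d$ endomorphisms of $H_*\mathcal M$. This has two consequences.

* A system on $Z$ extends to $Z\vee S^{d+1}$ with any prescribed action of the new generator.
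* It extends over a cell attached along a class in $\pi_d(\Omega Z)$ whenever the Hurewicz image of that class acts as zero.

### 7.2. Torsion at every prime

Complexes with torsion of all prime orders in their loop homology are due to Anick [An1] and Avramov [Av]. We give a short construction with the exact property we need. It uses a bimodule device in the style of Lemaire [Le].

**Lemma 7.2.** *There is a simply connected finite complex $B$ of dimension $8$ such that, for every $p$, some odd-degree class $\zeta\in H_*(\Omega B;\mathbb F)$ has $\beta\zeta\ne0$.*

*Proof.* Let $W=S^3\vee S^3\vee S^3$ and $T=H_*(\Omega W;\mathbb Z)=\mathbb Z\langle x,y,t\rangle$, with generators of degree $2$. Put
$$Q=T/(xy-yx-y^2,\ tx,\ xt),\qquad\omega=ty^{p+1}t .$$
In $Q$ we have $xy^p=y^px+py^{p+1}$. Multiplying on both sides by $t$ gives $p\omega=0$.

The element $\omega$ is nonzero in $Q\otimes\mathbb F$. To see this, let $x$ act on $\mathbb F[y]$ as $y^2\,d/dy$, and let $y$ act by multiplication. Let $t$ send a polynomial to its coefficient of $y^{p+1}$, regarded as a constant. The three relations hold, and $\omega$ sends $y^{p+1}$ to $1$.

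Let $T\otimes T=H_*(\Omega(W\times W);\mathbb Z)$ act on $Q$. The generators of the first factor act by left multiplication, and those of the second by right multiplication. Then $Q$ is the quotient of $T\otimes T$ by the left ideal generated by six elements $\lambda_i$. These are $f\otimes1-1\otimes f$ for $f=x,y,t$, and $\kappa\otimes1$ for the three relators $\kappa$.

Let $\iota$ be the degree $2$ loop class of the last sphere in $(W\times W)\vee S^3$. Each $\operatorname{ad}(\lambda_i)\iota$ is the Hurewicz image of a sum of iterated Samelson products. Attach six cells along these classes to form $B$. The cells have dimensions $6$ and $8$, and do not depend on $p$.

The map $T\otimes T\to H_*(\Omega B;\mathbb Z)$ given by $\lambda\mapsto\operatorname{ad}(\lambda)\iota$ now factors through $Q$. So $z=\operatorname{ad}(\omega\otimes1)\iota$ satisfies $pz=0$.

The chain algebra of $\Omega(W\times W)$ is equivalent to $T\otimes T$. Hence $\mathbb F\oplus\Sigma^2(Q\otimes\mathbb F)$, with trivial action on the first summand, defines a local system on $W\times W$. Let $\iota$ send $1\in\mathbb F$ to $1\in Q\otimes\mathbb F$ and kill the second summand. Then $\operatorname{ad}(\lambda)\iota$ sends $1$ to $\lambda\cdot1$ and kills the second summand. So the system extends to $B$, and $z$ acts nontrivially.

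Thus the mod $p$ reduction of $z$ is nonzero. It has even degree, and it is a Bockstein because $pz=0$. ∎

### 7.3. Making the torsion commute

Put
$$X_1=(B\vee S^2)\times(B\vee S^4),\qquad X_0=X_1\cup_B(B\times S^3).$$
The second space is the homotopy pushout along the diagonal $B\to B\times B\subset X_1$ and the inclusion $B\times*\subset B\times S^3$.

Let $e_1,e_2,s$ be the loop classes of $S^2,S^4,S^3$. They have degrees $1,3,2$. Form $X$ from $X_0$ by attaching two cells to kill the Samelson expressions
$$[s,e_1]-e_2\qquad\text{and}\qquad[s,e_2].\tag{7.1}$$
Then $X$ is simply connected, finite, of dimension $16$, and independent of $p$.

Let $H=H_*(\Omega B;\mathbb F)$, and let $\delta:H\to H_*(\Omega X;\mathbb F)$ be induced by the diagonal copy of $B$. Using the adjoint action of the Hopf algebra, define
$$e_i(z)=\operatorname{ad}(\delta z)\,e_i\qquad(z\in H).$$
These classes are primitive. Also $\beta e_i(z)=e_i(\beta z)$, because $z\mapsto e_i(z)$ is induced by a conjugation map $\Omega B\times S^{|e_i|}\to\Omega X$.

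**Lemma 7.3.** *For all $z,z'\in H$ we have $[e_2(z),e_2(z')]=0$.*

*Proof.* In the product $\Omega X_1$, conjugation preserves each factor. So $e_1(z)$ comes from the first factor and $e_2(z')$ from the second. Hence
$$[e_1(z),e_2(z')]=0 .$$
The class $s$ commutes with $\delta H$, because $X$ contains $B\times S^3$. By (7.1), it follows that $[s,e_1(z)]=e_2(z)$ and $[s,e_2(z')]=0$. Apply the derivation $[s,-]$ to the displayed equation. ∎

**Lemma 7.4.** *The map $z\mapsto e_2(z)$ is injective.*

*Proof.* Let $\mathcal A=C_*(\Omega B;\mathbb F)$. The loop chain algebra of the $i$-th factor of $X_1$ is equivalent to the free product of $\mathcal A$ with the free algebra on the cycle $e_i$. It has a module
$$\mathcal M_i=\mathbb F\oplus\mathcal A\epsilon_i,\qquad|\epsilon_i|=|e_i|,\quad e_i\cdot1=\epsilon_i,\quad e_i\cdot\mathcal A\epsilon_i=0,$$
where $\mathcal A$ acts trivially on $\mathbb F$ and by left multiplication on $\mathcal A\epsilon_i$. This module maps onto the trivial module $\mathbb F$.

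Pull both systems back to $X_1$ and form $\mathcal M=\mathcal M_1\times_{\mathbb F}\mathcal M_2$. Its restriction to the diagonal copy of $B$ is the direct sum
$$\mathbb F\oplus\mathcal A\epsilon_1\oplus\mathcal A\epsilon_2 .$$
This extends over $B\times S^3$ as the sum of the trivial system $\mathbb F$ and the external tensor product of $\mathcal A\epsilon_1$ with $\mathbb F[s]/(s^2)$, where $\epsilon_2=s\epsilon_1$. Gluing gives a local system on $X_0$.

Its homology is $\mathbb F\oplus H\epsilon_1\oplus H\epsilon_2$, with the following actions.

* The class $e_i$ sends $1$ to $\epsilon_i$, and kills $H\epsilon_1\oplus H\epsilon_2$.
* The class $s$ sends $z\epsilon_1$ to $z\epsilon_2$, and kills $\mathbb F\oplus H\epsilon_2$.

Both expressions in (7.1) act as zero, so the system extends to $X$. There $e_2(z)\cdot1=z\epsilon_2$. ∎

**Proof of Theorem D.** Take $\zeta$ from Lemma 7.2 and put $v=e_2(\zeta)$. This is a primitive class of even degree. By Lemma 7.4, $u=\beta v=e_2(\beta\zeta)$ is nonzero. By Lemma 7.3, $uv=vu$. Now apply Lemma 7.1. ∎

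## References

[An1] D. Anick, *A loop space whose homology has torsion of all orders*, Pacific J. Math. 123 (1986).

[An2] D. Anick, *Homotopy exponents for spaces of category two*, in Lecture Notes in Math. 1370, Springer, 1989.

[An3] D. Anick, *Hopf algebras up to homotopy*, J. Amer. Math. Soc. 2 (1989).

[An4] D. Anick, *Single loop space decompositions*, Trans. Amer. Math. Soc. 334 (1992).

[AM] G. Arone and M. Mahowald, *The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres*, Invent. Math. 135 (1999).

[Av] L. Avramov, *Torsion in loop space homology*, Topology 25 (1986).

[Bo] G. Boyde, *$p$-hyperbolicity of homotopy groups via $K$-theory*, Math. Z. 301 (2022).

[Ch] M. Ching, *Bar constructions for topological operads and the Goodwillie derivatives of the identity*, Geom. Topol. 9 (2005).

[CMN] F. Cohen, J. Moore and J. Neisendorfer, *Torsion in homotopy groups*, Ann. of Math. 109 (1979); *Exponents in homotopy theory*, in Ann. of Math. Studies 113 (1987).

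[Cu] E. Curtis, *Some relations between homotopy and homology*, Ann. of Math. 82 (1965).

[El] B. Eldridge, *Homotopy exponents of polyhedral products*, arXiv:2605.08707.

[FHT] Y. Félix, S. Halperin and J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[Go] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

[Gr] B. Gray, *On the sphere of origin of infinite families in the homotopy groups of spheres*, Topology 8 (1969).

[HST] Y. Hao, Q. Sun and S. Theriault, *Moore's conjecture for polyhedral products*, Math. Proc. Cambridge Philos. Soc. 167 (2019).

[Hu] R. Huang, *Homotopy of simply connected complexes with a spherical pair*, arXiv:2601.02247.

[HT] R. Huang and S. Theriault, *Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups*, Ann. Inst. Fourier 74 (2024).

[HW] R. Huang and J. Wu, *Exponential growth of homotopy groups of suspended finite complexes*, Math. Z. 295 (2020).

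[Il] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239, Springer, 1971.

[Jo] B. Johnson, *The derivatives of homotopy theory*, Trans. Amer. Math. Soc. 347 (1995).

[Le] J.-M. Lemaire, *Algèbres connexes et homologie des espaces de lacets*, Lecture Notes in Math. 422, Springer, 1974.

[Ma] A. Mathew, *Torsion exponents in stable homotopy and the Hurewicz homomorphism*, Algebr. Geom. Topol. 16 (2016).

[MW] C. McGibbon and C. Wilkerson, *Loop spaces of finite complexes at large primes*, Proc. Amer. Math. Soc. 96 (1986).

[Qu] D. Quillen, *Rational homotopy theory*, Ann. of Math. 90 (1969).

[Sc] J. Scott, *A torsion-free Milnor–Moore theorem*, J. London Math. Soc. 67 (2003).

[Se] P. Selick, *On conjectures of Moore and Serre in the case of torsion-free suspensions*, Math. Proc. Cambridge Philos. Soc. 94 (1983).

[SV] L. Stanton and F. Vylegzhanin, *Anick's conjecture for polyhedral products*, arXiv:2506.15573.

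[St] M. Stelzer, *Hyperbolic spaces at large primes and a conjecture of Moore*, Topology 43 (2004).

[Th] S. Theriault, *Moore's conjecture for connected sums*, Canad. Math. Bull. 67 (2024).
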